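\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\avg}{\operatorname{avg}}

\begin{document}

\title[Bounds without loss on flat tori]{Quasimode, Strichartz and decoupling estimates without loss for all exponents below the Stein--Tomas exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Bourgain--Demeter $\ell^2$ decoupling inequality for the paraboloid and the sphere in $\R^n$ holds with a constant independent of the scale, for every $n\ge2$ and every $2<p<\frac{2(n+1)}{n-1}$. This proves Bourgain's conjecture that $e^{it\Delta}$ maps $L^2(\T^d)$ to $L^p([0,1]\times\T^d)$ for all $p<\frac{2(d+2)}d$, in all dimensions and on all flat tori. It also shows that the $L^2$-normalized eigenfunctions of $-\Delta+V$ on a flat torus $\T^n$ are uniformly bounded in $L^p$ for $p<\frac{2(n+1)}{n-1}$, even for singular potentials $V\in L^q$, $q>\frac{n+1}2$.
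\end{abstract}

\maketitle

\section{Introduction and main results}

Our aim is to prove $L^p$ bounds that do not grow with the frequency for Schr\"odinger operators
$$H_V=-\Delta+V(x)$$
on flat tori, for all exponents below the Stein--Tomas exponent
$$p_c=\tfrac{2(n+1)}{n-1}.$$
On an arbitrary compact $n$-manifold, Sogge \cite{So} showed that for $2\le p\le p_c$ a normalized eigenfunction of frequency $\la$ has $L^p$ norm $O(\la^{\frac{n-1}2(\frac12-\frac1p)})$. Blair, Sire and Sogge \cite{BSS} extended this to critically singular potentials, and they drew attention to improved bounds for narrower spectral windows. Some improvements for tori are in \cite{BHSS}. Our first result removes the growth altogether. Here a flat torus is the quotient of Euclidean space by any lattice, and $H_V$ is defined by its quadratic form.

\begin{theorem}\label{thm1}
Let $\T^n$ be a flat torus, $n\ge2$, and let $V\in L^q(\T^n)$ be real valued, with $q>\frac{n+1}2$. If $2\le p<p_c$, then
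\begin{equation}\label{1.1}
\|u\|_{L^p(\T^n)}\le C_{p,V}\,\|(H_V-\la^2+i)u\|_{L^2(\T^n)},\qquad u\in\Dom(H_V),\quad\la\ge0 .
\end{equation}
In particular, the $L^2$-normalized eigenfunctions of $H_V$ form a bounded subset of $L^p(\T^n)$.
\end{theorem}

For $n=2$ and $p\le4$ the eigenfunction bound is due to Cooke \cite{Co} and Zygmund \cite{Zy} when $V=0$, and to Bourgain, Burq and Zworski \cite{BBZ} when $V\in L^2$. For the Laplacian on the square $2$-torus, Xie and Zhang \cite{XZ} recently obtained it for $p<6$, with further results at $p=6$. For $n\ge3$ and $V=0$, Bourgain and Demeter \cite{BD} proved it for $p\le p_c$ with a loss of $\la^\e$. Pezzi \cite{Pe} has sharp bounds for large $p$, where the norms do grow. Bourgain \cite{B2} conjectured uniform bounds on the square torus in the larger range $p<\frac{2n}{n-2}$, which we do not reach.

For the Schr\"odinger equation we obtain the whole conjectured range.

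\begin{theorem}\label{thm2}
Let $\T^d$ be a flat torus, $d\ge1$. If $2\le p<\frac{2(d+2)}d$, then
\begin{equation}\label{1.2}
\|e^{it\Delta}f\|_{L^p([0,1]\times\T^d)}\le C_p\|f\|_{L^2(\T^d)}.
\end{equation}
\end{theorem}

This was conjectured for the square torus by Bourgain \cite{B1} in 1993. It is well known that the Dirichlet kernel makes \eqref{1.2} fail at $p=\frac{2(d+2)}d$. The critical and supercritical parts of the conjecture were settled in \cite{BD} (see also \cite{KV}), while the subcritical part was obtained there only with a loss of $\e$ derivatives. The case $d=1$ of Theorem~\ref{thm2} was proved recently by Deng, Fan, Guo, Guo and Luo \cite{DFGGL}. On $\T^2$, Herr and Kwak \cite{HK} found the sharp logarithmic loss at $p=4$. For the status of the problem when $d\ge2$ we refer to \cite{WX} and to Burq and Zhu \cite{BZ}, who also explain what \eqref{1.2} implies for observability.

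Both theorems come from a decoupling inequality. Let $\Sigma\subset\R^n$ be the unit sphere or the paraboloid $\{(\xi,|\xi|^2/2):|\xi|\le1\}$, and let $\mathbf n_\zeta$ be a unit normal at $\zeta\in\Sigma$. Fix $b\ge1$ and $M>n$. Given $0<\delta\le1$ and a $\delta$-separated set $Z\subset\Sigma$, let $f_\zeta$, $\zeta\in Z$, be Schwartz functions with
$$\operatorname{supp}\hat f_\zeta\subset\{\zeta+y:\ |y|\le b\delta,\ |y\cdot\mathbf n_\zeta|\le b\delta^2\}.$$
Put $f=\sum f_\zeta$ and $W=\sum|f_\zeta|^2*w_\zeta$, where
$$w_\zeta(X)=\delta^{n+1}\bigl(1+\delta|X-(X\cdot\mathbf n_\zeta)\mathbf n_\zeta|+\delta^2|X\cdot\mathbf n_\zeta|\bigr)^{-M}.$$

\begin{theorem}\label{thm3}
Let $n\ge2$ and $2<p<p_c$. There are constants $C=C(n,p,b,M)$ and $C_0=C_0(n,p)$, independent of $\delta$, such that
\begin{equation}\label{1.3}
\|f\|_p^2\le C\sum_\zeta\|f_\zeta\|_p^2
\end{equation}
and
\begin{equation}\label{1.4}
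\bigl\|\bigl(|f|^2-C\e^{-C_0}W\bigr)_+\bigr\|_{p/2}\le\e\sum_\zeta\|f_\zeta\|_p^2,\qquad0<\e\le1.
\end{equation}
\end{theorem}

With a factor $\delta^{-\e}$ on the right, \eqref{1.3} is the theorem of Bourgain and Demeter \cite{BD}. For the parabola, Guth, Maldague and Wang \cite{GMW} reduced the loss to a power of $\log\frac1\delta$; see also the recent preprint \cite{Par} on constant loss in that case. Inequality \eqref{1.4}, which implies \eqref{1.3}, is a relative of the refined decoupling of \cite{GIOW}. We need it in order to induct on the dimension.

The usual induction on scales loses a constant at each of an unboundedly large number of steps. We induct instead on the number $N$ of hyperplanes needed to cover the normals $\mathbf n_\zeta$. The theorem in dimension $n-1$ gives \eqref{1.3} with a loss that is a power of $N$. If no hyperplane carries much of the mass, an $L^2$ argument modeled on the high-low method of \cite{GMW} gains a power for the square function. We then follow the covering numbers along a bounded list of scales. There are three cases. If they grow very quickly, we use a bilinear argument like the one in \cite{GLYZ}. If they stall, we use local decoupling. Otherwise we run a bounded number of steps of the arguments of Bourgain--Guth \cite{BG} and Bourgain--Demeter \cite{BD,BD2}.

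In \S2 we fix notation and collect some tools, and \S3 contains the lemmas about hyperplanes. In \S4 we deduce Theorem~\ref{thm3} from one self-improving estimate, which is proved in \S5. The applications to tori are in \S6.

\section{Some background}

We write $d=n-1$, $r=p/2$, $r'=r/(r-1)$, $X=(x,t)\in\R^d\times\R$ and $\zeta=(\xi,\tau)$. Implicit constants may depend on $n$, $p$, $b$ and the decay of the weights. Constants that occur in exponents depend only on $n$ and $p$. By $O_r(c)$ we mean a nonnegative function whose $L^r$ norm is $\lesssim c$.

\subsection{Cubes, plates and planes}
After splitting $Z$ into boundedly many parts and rotating, we may assume that we are on the graph of $\phi(\xi)=|\xi|^2/2$, or of $\phi(\xi)=-\sqrt{1-|\xi|^2}$ with $|\xi|\le\frac12$. The slope $v=\nabla\phi(\xi)$ is then a smooth change of variable. For a dyadic cube $Q$ with center $\xi_Q$ and side $\ell(Q)$, put
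$$\zeta_Q=(\xi_Q,\phi(\xi_Q)),\qquad v_Q=\nabla\phi(\xi_Q),\qquad n_Q=(-v_Q,1).$$
The \emph{plate} of $Q$ is the set where $|\xi-\xi_Q|\le b\ell(Q)$ and $|(\zeta-\zeta_Q)\cdot n_Q|\le b\ell(Q)^2$. A function denoted by $f_Q$ or $F_Q$ is always a Schwartz function with Fourier support in this plate.

Increasing $b$, we may assume that $\delta$ is a small power of two and that our functions $f_\theta$ are indexed by dyadic cubes $\theta$ of side $\delta$, called \emph{leaves}. For a set $A$ of leaves let $f_A=\sum_{\theta\in A}f_\theta$. If they all lie in $Q$, then $f_A$ has Fourier support in the plate of $Q$, for a larger but fixed $b$. We fix a number $B$ that is large in terms of this $b$. Splitting once more, we assume that the leaves are $B\delta$-separated and lie in a dyadic cube $Q_0$ with $\ell(Q_0)\le1/B$. We consider only dyadic subcubes of $Q_0$ that contain a leaf. When the leaves are given masses $m_\theta>0$, we write $m(A)$ and $m(Q)$ for the total mass in $A$ and in $Q$.

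A \emph{plane} is an affine hyperplane $\Pi$ in the space $\R^d$ of slopes. It \emph{meets} $Q$ if
$$\dist(v_Q,\Pi)\le B\ell(Q),$$
and then it also meets every cube containing $Q$. A family of cubes is \emph{covered} by a set of planes if each cube is met by one of them. For $0\le\kappa\le\frac12$ consider the statement
\begin{equation}\tag{$S_\kappa$}
\text{for every }b,\quad\|f\|_p^2\lesssim N^{2\kappa}\sum\|f_\theta\|_p^2\quad\text{if the leaves are covered by $N$ planes.}
\end{equation}
For cubes of one size, changing $B$ changes $N$ by a bounded factor, and the assumptions above can be restored by splitting. So $(S_\kappa)$ applies to any family of cubes of equal size, whatever the constant in their plates.

\subsection{Weights and local estimates}
Let $|X|_Q=\ell(Q)|x+tv_Q|+\ell(Q)^2|t|$. We denote by $w_Q$ a large negative power of $1+|X|_Q$, normalized in $L^1$. Then
\begin{equation}\label{2.1}
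|f_Q|^2\lesssim|f_Q|^2*w_Q,\qquad\text{and}\qquad w_Q*w_{Q'}\lesssim w_{Q'}\quad\text{if }Q'\subset Q.
\end{equation}
As usual, the order of decay of a weight may drop from one line to the next. This happens boundedly many times, and every estimate that introduces a weight holds for all orders. The exception is
$$W_Q=\sum_{\theta\subset Q}|f_\theta|^2*w_\theta,$$
where the order is always $M$ and the sum is always over all the leaves in $Q$. From now on $W=W_{Q_0}$.

Let $|\cdot|$ be a norm on a subspace $E$. A positive function $g$ is \emph{tempered} if $g(X+Y)\lesssim(1+|Y|)^Cg(X)$ for $Y\in E$. Sums, products and real powers of such functions are tempered. Convolving $g^{1/2}$ along $E$ with a nonnegative Schwartz function whose Fourier transform is supported in the dual unit ball, we obtain $\psi$ with $\psi^2\approx g$. Multiplying by $\psi$ and using Plancherel's theorem along $E$ gives
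\begin{equation}\label{2.2}
\int\Bigl|\sum f_j\Bigr|^2g\lesssim\sum\int|f_j|^2g,
\end{equation}
provided that the projections of the Fourier supports to $E^*$, enlarged by the dual unit ball, have bounded overlap.

For a cube $P$ and $\ell\le\ell(P)$, let
$$|X|_{P,\ell}=\ell^2\ell(P)^{-1}|x+tv_P|+\ell^2|t|.$$
Let $Q\subset P$. If $\ell(Q)\ge\ell$, adding the dual unit ball to the plate of $Q$ only increases $b$. If $\ell(Q)\le\ell^2/\ell(P)$, then $|X|_Q\lesssim|X|_{P,\ell}$, so that $|f_Q|^2*w_Q$ is tempered for this norm.

Tile $\R^n$ by parallelepipeds $R$ comparable to unit balls of $|\cdot|_{P,\ell}$, with centers $X_R$. Put
$$\|g\|_R^r=\int|g|^r(1+|X-X_R|_{P,\ell})^{-M'}dX,$$
with $M'$ large. Then $\sum_R\|g\|_R^r\approx\|g\|_r^r$, and $\|g\|_R\approx g(X_R)|R|^{1/r}$ if $g$ is tempered. Multiplying by a function $\psi$ as above, we see that $(S_\kappa)$ implies
\begin{equation}\label{2.3}
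\Bigl\|\chi\Bigl|\sum f_Q\Bigr|^2\Bigr\|_R\lesssim N^{2\kappa}\sum\bigl\|\chi|f_Q|^2\bigr\|_R
\end{equation}
for tempered $\chi$ and for cubes $Q\subset P$ of side $\ell$ that are covered by $N$ planes.

We also record two elementary facts. Suppose that $\|g_Q\|_r\le Dm(Q)$ for disjoint cubes $Q\subset P$, and that for each $R$ we are given a subfamily $\QQ_R$ of mass at most $\mu\,m(P)$. H\"older's inequality gives
\begin{equation}\label{2.4}
\sum_R\Bigl(\sum_{Q\in\QQ_R}\|g_Q\|_R\Bigr)^r\le(\mu m(P))^{r-1}\sum_{R,Q}m(Q)^{1-r}\|g_Q\|_R^r\lesssim\bigl(\mu^{1/r'}Dm(P)\bigr)^r.
\end{equation}
In the same way $\sum_{Q\in\QQ_X}|g_Q(X)|=O_r(\mu^{1/r'}Dm(P))$ if the subfamily depends on $X$.

Next, let $\pi_j,\rho_j\ge0$ with $\sum\pi_j\le1$, and suppose that $y^r>3\e^{r-1}\sum\pi_j\rho_j^r$. Then for every set $S$ of indices,
\begin{equation}\label{2.5}
\sum_{j\in S}\pi_j\rho_j\ge y\quad\Longrightarrow\quad\sum_{j\in S,\ \rho_j\ge y/3}\pi_j\ge\e/3.
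\end{equation}
Indeed, the terms with $\rho_j<y/3$ contribute at most $y/3$, and so do those with $\rho_j>y/\e$.

\subsection{A multilinear estimate}
We use Guth's endpoint form \cite{Gu} of the multilinear Kakeya inequality of \cite{BCT}. It says that if $\mathcal T_0,\dots,\mathcal T_d$ are finite families of cylinders of radius one in $\R^n$, and those in $\mathcal T_i$ make a sufficiently small angle with the $i$th coordinate axis, then for $c_T\ge0$
\begin{equation}\label{2.6}
\int\prod_i\Bigl(\sum_{T\in\mathcal T_i}c_T\mathbf 1_T\Bigr)^{1/d}\lesssim\prod_i\Bigl(\sum_{T\in\mathcal T_i}c_T\Bigr)^{1/d}.
\end{equation}
The next lemma is the ball inflation argument of \cite{BD2}, arranged so that nothing is lost when the transversality is poor. For $\frac{2n}{n-1}<p<p_c$ we set
$$\alpha=\frac1{d(r-1)}\in(\tfrac12,1).$$

\begin{lemma}\label{multi}
Let $\frac{2n}{n-1}<p<p_c$. Let $\la$ and $\varrho$ be dyadic numbers, with $\varrho$ small, and put $\la_k=\la\varrho^{2^k}$ for $0\le k\le k_*$. Let $\omega_0,\dots,\omega_d$ be cubes of side $\la_0$ such that the smallest singular value of the matrix $(v_{\omega_i}-v_{\omega_0})_{i\ge1}$ is $\gtrsim\la$. Suppose that functions $F_Q$ are given for their subcubes of sides $\la_k$, and that for $k<k_*$ each is the sum of the functions of its subcubes of side $\la_{k+1}$. If
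$$\sum_{Q\subset\omega_i,\ \ell(Q)=\la_k}\|F_Q\|_p^2\le a_i\quad(0\le k\le k_*),\qquad\Bigl\|\sum_{Q\subset\omega_i,\ \ell(Q)=\la_{k_*}}|F_Q|^2\Bigr\|_r\le\mu a_i,$$
then
$$\Bigl\|\prod_i\bigl(|F_{\omega_i}|^2*w_{\omega_i}\bigr)^{1/n}\Bigr\|_r\lesssim_{k_*}\mu^{\alpha^{k_*}}\prod_ia_i^{1/n}.$$
\end{lemma}

\begin{proof}
Let $R_k=\{\sum s_in_{\omega_i}:|s_i|\le\la_k^{-2}\}$, and let $w^k$ be an $L^1$-normalized weight adapted to $R_k$. This set contains a disc in $\{t=0\}$ of radius $\approx\la\la_k^{-2}=1/\la_{k+1}$. For $Q$ of side $\la_k$ put $g_Q=|F_Q|^2*w_Q*w^{k-1}$, omitting $w^{k-1}$ if $k=0$ and $w_Q$ if $k=k_*$. Let
$$I_k=\Bigl\|\prod_i\Bigl(\sum_{Q\subset\omega_i,\ \ell(Q)=\la_k}g_Q\Bigr)^{1/n}\Bigr\|_r.$$
Then $I_{k_*}\le\mu\prod a_i^{1/n}$, so it suffices to prove that $I_k\lesssim I_{k+1}^\alpha\prod a_i^{(1-\alpha)/n}$.

Let $R$ be a translate of $R_k$. Put $s=rd/n>1$ and $c_Q=(\avg_{2R}g_Q^s)^{1/s}$. The function $g_Q$ is essentially constant on segments of length $\la_k^{-2}$ parallel to $n_Q$. In the basis $(n_{\omega_i})$ we have $n_Q=n_{\omega_i}+O(\varrho)$ for $Q\subset\omega_i$. Hence \eqref{2.6}, rescaled to thin cylinders, gives
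$$\avg_R\prod_i\Bigl(\sum_{Q\subset\omega_i}c_Q^{1-s}g_Q^s\Bigr)^{1/d}\lesssim\prod_i\Bigl(\sum_{Q\subset\omega_i}c_Q\Bigr)^{1/d}.$$
Since $(\sum g_Q)^s\le(\sum c_Q)^{s-1}\sum c_Q^{1-s}g_Q^s$, it follows that $\avg_R\prod_i(\sum g_Q)^{r/n}\lesssim\prod_i(\sum c_Q)^{r/n}$. As $\frac1s=\alpha+\frac{1-\alpha}r$,
$$\sum c_Q\le\Bigl(\sum\avg_{2R}g_Q\Bigr)^\alpha\Bigl(\sum(\avg_{2R}g_Q^r)^{1/r}\Bigr)^{1-\alpha}.$$
By \eqref{2.2} with $E=\{t=0\}$ and by \eqref{2.1}, at every point of $R$ we have $\avg_{2R}g_Q\lesssim|F_Q|^2*w^k\lesssim\sum g_{Q'}$, where $Q'$ runs over the subcubes of $Q$ of side $\la_{k+1}$. Now sum over a tiling by translates $R$ and use the inequalities of H\"older and Minkowski.
\end{proof}

\section{Concentration near planes}

Until the end of \S5 we assume that Theorem~\ref{thm3} holds in dimension $n-1$ if $n\ge3$.

Let $\HH$ be a finite set of planes, one of which meets the cube $P$. The \emph{Whitney cubes} of $\HH$ in $P$ are the maximal subcubes met by no plane of $\HH$. Each leaf in $P$ lies in a Whitney cube or is met by $\HH$. A Whitney cube satisfies
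\begin{equation}\label{3.1}
B\ell(Q)<\min_{\Pi\in\HH}\dist(v_Q,\Pi)\le3B\ell(Q).
\end{equation}
So two of them have comparable sides if their distance is at most a small multiple of $B$ times the larger side.

\subsection{Families covered by few planes}

\begin{lemma}\label{few}
$(S_{1/2})$ holds. Moreover, there is an integer $C_0=C_0(n,p)$ with the following property. Suppose that the cubes $Q$ have equal size and are covered by $N$ planes, or that they are Whitney cubes of a set of $N$ planes. Then, for $0<\e\le1$,
\begin{equation}\label{3.2}
\Bigl|\sum f_Q\Bigr|^2\lesssim(N/\e)^{C_0}\sum|f_Q|^2*w_Q+O_r\Bigl(\e\sum\|f_Q\|_p^2\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
Assign each cube to a nearest plane. By the Cauchy--Schwarz inequality it suffices to treat the cubes assigned to one plane $\Pi=\{v:\eta\cdot v=c\}$, where $|\eta|=1$ and $|c|\lesssim1$.

Suppose first that all cubes have side $\ell$. If $n=2$ there are only $O(1)$ of them. If $n\ge3$, project the frequency space along $e=(\eta,c)$. For the sphere, $|\zeta\cdot e|\lesssim\ell$ on the plates, so they project into an $O(\ell^2)$-neighborhood of the unit sphere of $e^\perp$. For the paraboloid, use the coordinates $\xi'=\xi-(\eta\cdot\xi)\eta$ and $\tau-c\,\eta\cdot\xi$, and note that
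$$\phi(\xi)-c\,\eta\cdot\xi=\tfrac12|\xi'|^2-\tfrac12c^2+O(\ell^2)$$
there. In both cases the plates project into boundedly overlapping plates in dimension $n-1$. We apply \eqref{1.3} and \eqref{1.4} on each translate of $e^\perp$, and integrate using Minkowski's inequality. The weights that arise are adapted to subsets of $\{|X|_Q\lesssim1\}$, so by \eqref{2.1} they may be replaced by $w_Q$. This proves $(S_{1/2})$ and the first case of \eqref{3.2}.

For Whitney cubes, let $f_k$ be the sum of the $f_Q$ with $\ell(Q)=2^{-k}$. Consider the affine function $\eta\cdot\xi-c$ for the paraboloid, or $\eta\cdot\xi+c\tau$ for the sphere. By \eqref{3.1} its modulus is $\approx2^{-k}$ on the Fourier support of $f_k$. So on each line parallel to its gradient, after a common modulation, $f_k$ has frequencies of size $\approx2^{-k}$. On such a line let $g_k$ be the convolution of $|f_k|^2$ with a normalized weight of width $2^k$, and put $G_k=(\sum_{l\ge k}g_l)^{1/2}$ and $G=(\sum g_l)^{1/2}$. We claim that $F=\sum f_k$ satisfies
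\begin{equation}\label{3.3}
\int_{|F|>2TG}|F|^p\lesssim T^{-p}\int G^p,\qquad T\ge1.
\end{equation}
Integrating this over the lines, and applying the first part of the proof to each $f_k$, gives \eqref{3.2}.

The claim is a good-$\la$ inequality of a standard kind. Since $G_k$ is tempered at scale $2^k$, for $y>0$ there is a cutoff $\psi_k$, smooth at that scale, which equals one near $\{G_k\le y\}$ and is supported in $\{G_k\le Cy\}$. Let $\Phi_k$ be the primitive of $f_k$ with the same Fourier support. Put $\tilde f_k=(\psi_k\Phi_k)'$ and $a_k=g_k^{1/2}\mathbf 1_{\{G_k\le Cy\}}$. Then $F=\sum\tilde f_k$ on $\{G\le y\}$, and $\sum a_k^2\lesssim\min(G,y)^2$. Also $|(\psi_k\Phi_k)^{(j)}|\lesssim2^{(1-j)k}a_k$ for $j\le2$. So the Littlewood--Paley piece of $\tilde f_k$ at frequency $2^{-l}$ is bounded by $C2^{-|k-l|}$ times the Hardy--Littlewood maximal function of $a_k$. The Littlewood--Paley and Fefferman--Stein inequalities in $L^{2p}$ now give
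$$|\{|F|>Ty,\ G\le y\}|\lesssim(Ty)^{-2p}\int\min(G,y)^{2p}.$$
Multiplying by $T^py^{p-1}$ and integrating in $y$ proves \eqref{3.3}.
\end{proof}

\subsection{Families that avoid every plane}

\begin{lemma}\label{spread}
There is $0<\gamma<1$, depending only on $p$, with the following property. Let $\QQ$ be a family of disjoint subcubes of $P$ such that those met by any one plane have mass $\lesssim\mu\,m(P)$. Let $f_Q$ be the sum of $f_\theta$ over some of the leaves in $Q$, and suppose that $\|f_Q\|_p^2+\sum_{\theta\subset Q}\|f_\theta\|_p^2\lesssim Dm(Q)$. Then
$$\sum_{Q\in\QQ}|f_Q|^2*w_Q\lesssim W_P+O_r(\mu^\gamma Dm(P)).$$
\end{lemma}

\begin{proof}
The diagonal terms $|f_\theta|^2*w_Q$ add up to $O(W_P)$ by \eqref{2.1}. Write the rest of $|f_Q|^2*w_Q$ as $m(Q)g_Q$, so that $\|g_Q\|_r\lesssim D$. Since the leaves are separated, on the Fourier support of $g_Q$ we have $|\xi|\ge\delta$, and therefore $|\tau-v_Q\cdot\xi|\le\frac12B\ell(Q)|\xi|$.

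Fix $\beta\in C_0^\infty((-1,1))$ equal to one on $[-\frac12,\frac12]$, and let $T_Q$ be the Fourier multiplier with symbol $\beta\bigl((\tau-v_Q\cdot\xi)/(B\ell(Q)|\xi|)\bigr)$. Then $T_Qg_Q=g_Q$. A linear change of variables turns the symbol into $\beta(\tau/|\xi|)$, so the $T_Q$ are uniformly bounded on $L^s$ for $1<s<\infty$. Hence, for arbitrary functions $u_Q$ and with $\pi_Q=m(Q)/m(P)$,
$$\Bigl\|\sum\pi_QT_Qu_Q\Bigr\|_s\lesssim\Bigl(\sum\pi_Q\|u_Q\|_s^s\Bigr)^{1/s}.$$
If the symbol of $T_Q$ is nonzero at $(\xi,\tau)$, then the plane $\{v:\xi\cdot v=\tau\}$ meets $Q$. So for $s=2$, Plancherel's theorem and the Cauchy--Schwarz inequality give the last bound with an extra factor $\mu^{1/2}$. Interpolation gives a factor $\mu^\gamma$ for $s=r$. Take $u_Q=g_Q$.
\end{proof}

\subsection{Choosing the planes}
The next lemma allows us to use the two previous ones together. It and its proof are taken from the theory of stable committees in social choice \cite{CJMW,JMW}, with leaves as voters and planes as candidates.

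\begin{lemma}\label{choice}
Given masses $m_\theta$, a cube $P$ and an integer $N\ge1$, there is a set $\HH$ of $O(N)$ planes such that the Whitney cubes of $\HH$ in $P$ met by any one plane have mass $\lesssim m(P)/N$. This remains true if planes are added to $\HH$.
\end{lemma}

\begin{proof}
Let $e_\theta(\Pi)$ be the number of cubes between $\theta$ and $P$ that $\Pi$ meets, and put $e_\theta(S)=\max_{\Pi\in S}e_\theta(\Pi)$. We need
$$m\{\theta:e_\theta(\Pi)>e_\theta(\HH)\}\lesssim m(P)/N\quad\text{for all }\Pi.$$
There are finitely many functions $\theta\mapsto e_\theta(\Pi)$, so we may work with finitely many planes. If $\Pi$ and the $N$ elements of $S$ are drawn independently from any one distribution, then $e_\theta(\Pi)>e_\theta(S)$ with probability at most $1/N$. By the minimax theorem there is thus a random set $S$ of at most $N$ planes such that the expectation of $m\{\theta:e_\theta(\Pi)>e_\theta(S)\}$ is at most $m(P)/N$ for every $\Pi$.

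Let $\bar e_\theta$ be a median of $e_\theta(S)$. Then $m\{e_\theta(\Pi)>\bar e_\theta\}\le2m(P)/N$ for every $\Pi$. Also, some realization of $S$ has $e_\theta(S)\ge\bar e_\theta$ on a set of leaves carrying half of the mass. Put these planes in $\HH$, remove those leaves, and repeat, using $\lceil2^{-k/2}N\rceil$ planes at step $k$. Stop when the remaining mass is at most $m(P)/N$. This uses $O(N)$ planes, and the exceptional mass at step $k$ is $O(2^{-k/2}m(P)/N)$.
\end{proof}

\section{Proof of Theorem~\ref{thm3}}

If $\nu$ is a probability measure on a finite set of planes, let $\nu(Q)$ be the measure of the planes meeting $Q$. The heart of the proof is the following.

\begin{prop}\label{main}
Let $\frac{2n}{n-1}<p<p_c$. There are constants $C_*>\eta>0$, depending only on $n$ and $p$, with the following property. Assume $(S_\kappa)$ and let $0\le\tilde\kappa\le\kappa$. Let masses $m_\theta$ with sum one, a measure $\nu$, numbers $D>0$ and $a\in(0,\infty]$, and an integer $L\ge1$ be given. Suppose that for every cube $Q$ and every set $A$ of leaves in $Q$
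\begin{align}
\|f_A\|_p^2&\le D\,\nu(Q)^{2\tilde\kappa}\,m(A),\label{4.1}\\
\|\min(W_Q,\,a\,m(Q))\|_r&\le2^{-C_*L}D\,m(Q).\label{4.2}
\end{align}
Then
$$\|f\|^2_{L^p(\{W\le a\})}\lesssim2^{(C_*(\kappa-\tilde\kappa)-\eta)L}D.$$
\end{prop}

When $\tilde\kappa=0$ the factor involving $\nu$ is absent. We apply the proposition three times, with $\frac{2n}{n-1}<p<p_c$ and $\sum\|f_\theta\|_p^2=1$.

\smallskip
\emph{Step 1: $(S_\kappa)$ holds for every $\kappa>0$.} Assume $(S_\kappa)$, and let the leaves be covered by $N$ planes. Take $\nu$ uniform on these planes, $m_\theta=\|f_\theta\|_p^2$, $\tilde\kappa=\kappa$ and $a=\infty$. The leaves in $Q$ are covered by $N\nu(Q)$ planes, so \eqref{4.1} holds with $D=CN^{2\kappa}$. Since $\|W_Q\|_r\le m(Q)$, for large $N$ we have \eqref{4.2} with $2^{C_*L}\approx N^{2\kappa}$. The conclusion is $(S_{(1-\eta/C_*)\kappa})$. Now iterate, starting from $(S_{1/2})$.

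\smallskip
\emph{Step 2: \eqref{1.3} holds.} Keep the same masses, and let $D=\max_A\|f_A\|_p^2/m(A)$. Discarding leaves and renormalizing, we may assume that $\|f\|_p^2=D$. Take $\tilde\kappa=0$, $\kappa=\eta/(2C_*)$ and $a=\infty$. If $D\ge2^{C_*L}$, the proposition gives $D\lesssim2^{-\eta L/2}D$. This is false once $L$ is a large constant. Hence $D\lesssim1$.

\smallskip
\emph{Step 3: a localized estimate.} Put $U=\sum\|f_\theta\|_2^2$ and $m_\theta=\frac12(\|f_\theta\|_p^2+\|f_\theta\|_2^2/U)$. By Step 2 we may take $\kappa=\tilde\kappa=0$ and $D\approx1$. As $\int W_Q\le2Um(Q)$, the left side of \eqref{4.2} is at most $(2a^{r-1}U)^{1/r}m(Q)$. Choose $L$ as large as this bound permits, or use \eqref{1.3} if no $L\ge1$ is allowed. With $\vartheta=\eta/C_*$ we obtain, in homogeneous form,
\begin{equation}\label{4.3}
\int_{W\le a}|f|^p\lesssim\Bigl(a^{r-1}\sum\|f_\theta\|_2^2\Bigr)^\vartheta\Bigl(\sum\|f_\theta\|_p^2\Bigr)^{r(1-\vartheta)}.
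\end{equation}

\smallskip
\emph{Step 4: \eqref{1.4} holds for all $2<p<p_c$.} Fix $p_1$ with $\max(p,\frac{2n}{n-1})<p_1<p_c$. Normalize so that the masses $m_\theta=\|f_\theta\|_p^2$ have sum one. Let $g(\theta,X)=|f_\theta(X)|/\sqrt{m_\theta}$, and let $\mathbf m$ be the product of $(m_\theta)$ and Lebesgue measure. Thus $\int g^p\,d\mathbf m=1$.

Write $f_\theta=k_\theta*f_\theta$, where $\hat k_\theta$ is a bump function adapted to the plate. Given $y>0$ and $T\ge2$, split the second factor according as $g<y/T$, $y/T\le g\le Ty$, or $g>Ty$. This gives $f=f^-+f^0+f^+$. The pieces have Fourier supports in doubled plates, and the function $W$ associated with $f^0$ is $O(W)$. Orthogonality and \eqref{1.3} for $p_1$ give
$$|\{|f^+|>y\}|\lesssim y^{-2}\int_{g>Ty}g^2\,d\mathbf m,\qquad|\{|f^-|>y\}|\lesssim y^{-p_1}\int_{g<y/T}g^{p_1}\,d\mathbf m.$$
By \eqref{4.3} for $p_1$, there is $c=c(n,p)>0$ such that for $H\ge1$
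$$|\{|f^0|>y,\ W\le y^2/H\}|\lesssim H^{-c}\,T^{p_1}\,\mathbf m\{y/T\le g\le Ty\}.$$
Multiplying by $y^{p-1}$ and integrating, we get
$$\int_{|f|^2>36HW}|f|^p\lesssim T^{2-p}+T^{p-p_1}+H^{-c}T^{p+p_1}.$$
Taking $T$ and then $H$ to be suitable powers of $1/\e$ proves \eqref{1.4}. Its case $\e=1$ gives \eqref{1.3}.\qed

\section{Proof of Proposition~\ref{main}}

With $C_0$ as in Lemma~\ref{few}, put
$$\Gamma_1=\lceil r'(2C_0+2)\rceil,\qquad J=2^{\Gamma_1L},\qquad\Gamma=2C_0+3\Gamma_1+5.$$
We shall choose further large integers depending only on $n$ and $p$, in this order: $C_2$ and $C_3$, then a power of two $K$, then $\Gamma_2$, and last $C_4$. We set
$$L_2=\Gamma_2L,\qquad L_3=C_3L_2,\qquad\Lambda=2^{C_4L},\qquad C_*=4C_4,\qquad E=2^{4(\kappa-\tilde\kappa)L_3}.$$
By \eqref{4.1} we may assume that $L$ is large. Terms containing a negative power of $\Lambda$ will only be multiplied by factors $2^{CL}$ with $C$ independent of $C_4$. We call them \emph{negligible} and omit them.

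\subsection{Localization and a first reduction}
For $j=0,1,2,3$ let
$$\chi^j_Q=\Bigl(1+\frac{W_Q}{\Lambda^ja\,m(Q)}\Bigr)^{-1},$$
and let $\chi^0=\chi^0_{Q_0}$. The function $\chi_P^j$ is tempered for $|\cdot|_{P,\ell}$ whenever $\ell^2\ge\delta\ell(P)$, and in particular for $|\cdot|_P$. By \eqref{4.2},
\begin{equation}\label{5.1}
\|\chi_Q^jW_Q\|_r\le\Lambda^{-1}Dm(Q).
\end{equation}
For disjoint cubes $Q\subset P$ we have $\sum W_Q\le W_P$. So by Markov's inequality, at each point $X$,
\begin{equation}\label{5.2}
\chi_P^j(X)\le\chi_Q^{j+1}(X),\quad\text{except for cubes $Q$ of total mass at most }m(P)/\Lambda.
\end{equation}
By \eqref{2.4} and its pointwise form, the exceptional cubes will always make a negligible contribution. As $\chi^0\ge\frac12$ on $\{W\le a\}$, the proposition will follow, with $\eta=1/(2r')$, from
\begin{equation}\label{5.3}
\|\chi^0|f|^2\|_r\lesssim L^C2^{-L/r'}ED.
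\end{equation}
In proving this we are free to split the leaves into $L^{O(1)}$ sets.

Apply Lemma~\ref{choice} to $Q_0$ with $N=2^L$. The leaves met by the resulting planes satisfy \eqref{5.3}, by \eqref{3.2} and \eqref{5.1}. The others lie in Whitney cubes, which we denote by $\sigma$. Each of these is met by some plane, so $m(\sigma)\lesssim2^{-L}$. After splitting into $O(1)$ sets, we may assume that distinct cubes $\sigma,\sigma'$ are at distance at least $\ell(\sigma)+\ell(\sigma')$.

By \eqref{3.2} with $\e=2^{-L}$, and by \eqref{5.2}, any set $A$ of these leaves satisfies
$$\|\chi^0|f_A|^2\|_r\lesssim2^{2C_0L}\sum_\sigma\|\chi^1_\sigma|f_{A\cap\sigma}|^2\|_r+2^{-L}D.$$
So $A$ is disposed of if for every $\sigma$
\begin{equation}\label{5.4}
\|\chi^1_\sigma|f_{A\cap\sigma}|^2\|_r\lesssim2^{-(2C_0+1)L}EDm(\sigma).
\end{equation}
We shall twice use the elementary inequality
\begin{equation}\label{5.5}
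\Bigl|\sum_{j=1}^Nz_j\Bigr|^2\lesssim\Bigl(\sum_j|z_j|^p\Bigr)^{1/r}+N^2\sum_{j\ne j'}\min(|z_j|^2,|z_{j'}|^2).
\end{equation}

\subsection{Passing to a common scale}
Fix $\sigma$. Use Lemma~\ref{choice} in $\sigma$ with $N=2^{L_2}$ and $N=2^{L_3}$ to obtain sets $\HH_2\subset\HH_3$. The leaves met by $\HH_3$ satisfy \eqref{5.4}, again by \eqref{3.2} and \eqref{5.1}. Every other leaf lies in Whitney cubes $Q_3(\theta)\subset Q_2(\theta)$ of $\HH_3$ and $\HH_2$. Put
$$I(\theta)=[\ell(Q_3(\theta)),\,\ell(Q_2(\theta))].$$
Select $O(J)$ dyadic lengths so that, for each complementary open interval, the leaves with $\ell(Q_2(\theta))$ in that interval have mass at most $m(\sigma)/J$.

We claim that the leaves for which $I(\theta)$ contains no selected length satisfy \eqref{5.4}. Group them according to the complementary interval containing $I(\theta)$, and apply \eqref{5.5}. By \eqref{4.1}, the first term is $O_r(J^{-1/r'}Dm(\sigma))$, which is acceptable.

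For two different groups $A$ and $A'$, suitably ordered, there is $\ell$ such that
$$\ell(Q_3(\theta))>\ell>\ell(Q_2(\theta')),\qquad\theta\in A,\ \theta'\in A'.$$
By \eqref{3.2} for the Whitney cubes of $\HH_2$,
$$|f_{A'}|^2\lesssim2^{2C_0L_2}G+O_r(2^{-L_2}Dm(\sigma)),\qquad G=\sum_{Q_2}|f_{A'\cap Q_2}|^2*w_{Q_2}.$$
Here $\|G\|_r\le Dm(\sigma)$, and both $G$ and $\chi^1_\sigma$ are tempered for the norm $\ell|x|$ on $\{t=0\}$. So \eqref{2.2}, Lemma~\ref{spread} and \eqref{5.1} give
$$\int\chi_\sigma^1G^{r-1}|f_A|^2\lesssim\int\chi^1_\sigma G^{r-1}\sum_{Q_3}|f_{A\cap Q_3}|^2\lesssim2^{-\gamma L_3}(Dm(\sigma))^r.$$
If $C_3$ is large, this yields $\|\chi_\sigma^1\min(|f_A|^2,|f_{A'}|^2)\|_r\lesssim2^{-L_2}Dm(\sigma)$. The claim follows when $\Gamma_2$ is large.

\subsection{Covering numbers}
Assign to each remaining leaf a selected length $\ell\in I(\theta)$. For given $\sigma$ and $\ell$, let $\varrho\le1$ be the smallest dyadic number with $\ell(\sigma)\varrho^K\ge\ell$, and put
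$$\ell_k=\ell(\sigma)\varrho^k,\quad0\le k\le K,\qquad\text{so that }\delta\le\ell\le\ell_K<2^K\ell.$$

Let $k<l$, and let $P\subset\sigma$ have side $\ell_k$. Choose planes $\Pi_1,\Pi_2,\dots$ in turn, so that $\Pi_j$ meets the largest possible mass of subcubes of $P$ of side $\ell_l$ that have not been met before. A leaf whose subcube is first met by $\Pi_j$ receives the label
$$s(k,l)=\min(\lfloor\log_2j\rfloor,\,2L_3).$$
We also put $s(k,k)=0$. A \emph{class} consists of the leaves with given $\sigma$, $\ell$ and array of labels $s$. A cube has \emph{level} $k$ if it has side $\ell_k$ and contains a leaf of the class. The mass gained at step $j$ is at most $m(P)/j$. Therefore, if $P$ has level $k$,
\begin{align}
&\text{its level $l$ subcubes met by any one plane have mass}\le2^{-s(k,l)}m(P),\label{5.6}\\
&\text{its level $l$ subcubes are covered by $2^{s(k,l)+1}$ planes, if }s(k,l)<2L_3.\label{5.7}
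\end{align}

We discard three sets of leaves.

First, since $\ell\ge\ell(Q_3(\theta))$, the level $K$ cubes of a class are covered by $O(2^{L_3})$ planes. If the labels of some intervals $[k,l]$ with disjoint interiors have sum at least $2L_3$, iterating \eqref{5.6} shows that the class has mass $\lesssim2^{-L_3}m(\sigma)$. We discard it.

Second, since $\ell\le\ell(Q_2(\theta))$, the leaves of a class whose level $K$ cubes are met by one plane have mass $\lesssim2^{-L_2}m(\sigma)$. So by \eqref{5.7} a class with $s(0,K)\le L_2/2$ has mass $\lesssim2^{-L_2/2}m(\sigma)$. We discard it too.

Third, let $Q^l(\theta)$ be the level $l$ cube containing $\theta$. Using \eqref{5.6} twice and integrating in $\nu$, we see that the sum of $m_\theta\nu(Q^l(\theta))$ over a class is at most $2^{-s(0,k)-s(k,l)}m(\sigma)$. We discard $\theta$ if $\nu(Q^l(\theta))>2^{(\Gamma_1+2)L-s(0,k)-s(k,l)}$ for some $k\le l$.

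There are $O(JL^C)$ classes in each $\sigma$, so the total discarded mass is $O(2^{-L})$. By \eqref{4.1} these leaves satisfy \eqref{5.3}. For the remaining classes,
\begin{equation}\label{5.8}
s(0,K)>L_2/2,\qquad\sum s(k,l)<2L_3\ \text{ for intervals with disjoint interiors}.
\end{equation}
Moreover, for every set $A$ of leaves inside a level $l$ cube, and for $k\le l$,
\begin{equation}\label{5.9}
\|f_A\|_p^2\le D_{k,l}\,m(A),\qquad D_{k,l}=2^{(\Gamma_1+2)L-2\tilde\kappa(s(0,k)+s(k,l))}D.
\end{equation}
There are $L^{O(1)}$ arrays $s$, so we may assume that all leaves have the same one. When a class is fixed, $f_Q$ now denotes the sum over the leaves of that class in $Q$. We distinguish three cases.

\subsection{Case I: rapid growth}
Suppose that for some $1\le h\le K/2$
\begin{equation}\label{I}
s(h,2h)\ge C_2\,u,\qquad u=s(0,h)+\Gamma L.
\end{equation}
Here we prove \eqref{5.3} directly. Collect the cubes $\sigma$ into $O(2^L)$ groups of mass $O(2^{-L})$ and apply \eqref{5.5}. The first term is $O_r(2^{-L/r'}D)$. So it suffices to show that two different groups $A,A'$ satisfy
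\begin{equation}\label{5.11}
\|\chi^0\min(|f_A|^2,|f_{A'}|^2)\|_r\lesssim2^{-5L}D.
\end{equation}

Apply \eqref{3.2} to the cubes $\sigma$ with $\e=2^{-u}$. Then apply the Cauchy--Schwarz inequality to the $O(J)$ classes in each $\sigma$, and \eqref{3.2} to their level $h$ cubes with $\e=2^{-(2C_0+3)u}$. Together with \eqref{5.2} this gives
$$\chi^0|f_A|^2\lesssim2^{C_1u}\sum\pi_Q\rho_Q+O_r(2^{-u}D),\qquad\rho_Q=\frac{\chi_Q^1\,(|f_Q|^2*w_Q)}{m(Q)}.$$
Here $C_1$ depends only on $C_0$, and the sum is over the classes in $A$ and their level $h$ cubes. The weights $\pi_Q\approx m(Q)/J$ have sum at most one, and $\|\rho_Q\|_r\le D$. The same holds for $A'$. By \eqref{2.5}, for $0<\e<1$,
$$\min\Bigl(\sum\pi_Q\rho_Q,\sum\pi_{Q'}\rho_{Q'}\Bigr)^r\lesssim\e^{r-1}\Bigl(\sum\pi_Q\rho_Q^r+\sum\pi_{Q'}\rho_{Q'}^r\Bigr)+\e^{-2}\sum\pi_Q\pi_{Q'}\min(\rho_Q,\rho_{Q'})^r.$$
So \eqref{5.11} follows for large $C_2$ once we show that, for some $c=c(n,p)>0$,
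\begin{equation}\label{5.12}
\int\min(\rho_Q,\rho_{Q'})^r\lesssim2^{-cs(h,2h)}D^r\qquad\text{if }Q\subset\sigma,\ Q'\subset\sigma',\ \sigma\ne\sigma'.
\end{equation}

Let $\delta_1=\ell(Q)^2/\ell(\sigma)$, the side of the level $2h$ cubes $Q''\subset Q$. By symmetry we may assume that $\ell(Q')^2/\ell(\sigma')\le\delta_1$. Let $z=|v_Q-v_{Q'}|\gtrsim\ell(\sigma)+\ell(\sigma')$. On the plate of $Q''$ we have $\zeta\cdot n_{Q'}=\zeta_{Q''}\cdot n_{Q'}+O(\delta_1z)$. Sort the cubes $Q''$ into slices $S$ according to the integer part of $\zeta_{Q''}\cdot n_{Q'}/(\delta_1z)$.

We have $|n_{Q'}|_{Q'}=\ell(Q')^2\lesssim\delta_1z$, and $|n_{Q'}|_\theta\lesssim\delta z\le\delta_1z$ for $\theta\subset Q$. Thus $g=|f_{Q'}|^2*w_{Q'}/m(Q')$ and $\chi^1_Q$ are tempered at scale $1/(\delta_1z)$ on the line spanned by $n_{Q'}$. Applying \eqref{2.2} to each translate of $f_Q$, we get
$$m(Q)\int\rho_Q\rho_{Q'}^{r-1}\lesssim\int\chi_Q^1g^{r-1}\sum_S|f_S|^2*w_Q\lesssim D^{r-1}\Bigl\|\chi_Q^1\sum_S|f_S|^2\Bigr\|_r.$$

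Regarded as a function of $v$, the quantity $\phi(\xi)-v_{Q'}\cdot\xi$ has gradient of size $\approx z$ at $v_Q$. On $Q$ it is affine up to an error $O(\ell(Q)^2)=O(\delta_1z)$. So each slice is covered by $O(1)$ planes. By \eqref{3.2}, Lemma~\ref{spread} and \eqref{5.6},
$$\sum_S|f_S|^2\lesssim\e^{-C_0}W_Q+O_r\bigl((\e^{-C_0}2^{-\gamma s(h,2h)}+\e)Dm(Q)\bigr).$$
Optimizing in $\e$ and using \eqref{5.1}, we obtain \eqref{5.12}.

\subsection{Case II: a gap}
In this case and the next, we shall find $k\le l$ with $k\le K/2$ such that, for each class and each of its level $k$ cubes $P$,
\begin{equation}\label{5.13}
\|\chi_P^2|f_P|^2\|_r\lesssim2^{2\kappa s(k,l)-\Gamma L}D_{k,l}\,m(P).
\end{equation}
Let us see why this is enough. Apply \eqref{2.3} on the tiles for $|\cdot|_{\sigma,\ell_k}$. Since $\ell_{2k}\ge\delta$, the functions $\chi^1_\sigma$ and $\chi_P^2$ are tempered for this norm. Using \eqref{5.2} at the center of each tile, and then \eqref{2.4} and Minkowski's inequality, we find that
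$$\|\chi_\sigma^1|f_\sigma|^2\|_r\lesssim2^{2\kappa s(0,k)}\sum_P\|\chi_P^2|f_P|^2\|_r\lesssim2^{(\Gamma_1+2-\Gamma)L}EDm(\sigma).$$
Adding up the $O(J)$ classes in $\sigma$ costs a factor $J^2$, and \eqref{5.4} follows from the choice of $\Gamma$.

Now suppose that for some $k\le K/2$ and $h\ge1$ with $k+2h\le K$,
\begin{equation}\label{II}
s^*=\max\bigl(s(k,k+h),\,s(k,k+2h)\bigr)\ge C_2\,u,\qquad u=s(k+h,k+2h)+\Gamma L.
\end{equation}
Let $l=k+h$. For a level $l$ cube $Q\subset P$, \eqref{3.2} gives
$$|f_Q|^2\lesssim2^{C_0u}G_Q+O_r(2^{-\Gamma L}D_{k,l}m(Q)),$$
where $G_Q$ is the sum of $|f_{Q'}|^2*w_{Q'}$ over its subcubes of level $k+2h$. The functions $G_Q$ and $\chi_P^2$ are tempered for $|\cdot|_{P,\ell_l}$. So on each tile for this norm, $\sum\|\chi_P^2G_Q\|_R\approx\|\chi_P^2\sum G_Q\|_R$. Applying \eqref{2.3} and summing over the tiles, we obtain
$$\|\chi_P^2|f_P|^2\|_r\lesssim2^{2\kappa s(k,l)}\Bigl(2^{C_0u}\Bigl\|\chi_P^2\sum G_Q\Bigr\|_r+2^{-\Gamma L}D_{k,l}m(P)\Bigr).$$
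By Lemma~\ref{spread}, \eqref{5.6} and \eqref{5.1}, the norm on the right is $\lesssim2^{-\gamma s^*}D_{k,l}m(P)$. This proves \eqref{5.13} if $\gamma C_2\ge C_0+1$.

\subsection{Case III: steady growth}
Suppose finally that \eqref{I} and \eqref{II} never hold. Put $\tilde s=s+\Gamma L$ and $A=C_2+1$. Then for $h,k\le K/2$
$$\tilde s(0,2h)\le A\,\tilde s(h,2h)\le A^2\tilde s(0,h),\qquad\tilde s(k,k+1)\le A\,\tilde s(k+1,k+2).$$
By \eqref{5.8} it follows that $\tilde s(K/8,K/4)\ge A^{-5}L_2/2$, and that $\tilde s(k,k+1)\ge A^{-3K}L_2$ for all $k\le K/2$. The second part of \eqref{5.8} provides $k$, with $k+n\le K/8$, for which $s(k,k+n)\le32nL_3/K$. If $\Gamma_2$ is large in terms of $K$, we therefore have
\begin{equation}\label{5.15}
s(k,k+1)\ge r'\Gamma L,\qquad s_1=s(k,k+n)\le\frac{32nC_3}K\,L_2,\qquad s_2=s\bigl(\tfrac K8,\tfrac K4\bigr)\ge\frac{L_2}{4A^5}.
\end{equation}
In particular $\varrho^{-d}\ge2^L$, so $\varrho$ is small. Let $P$ have level $k$, and write $D'=D_{k,k}$. We prove \eqref{5.13} with $l=k$.

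Let $Q$ and $\omega$ run over the subcubes of $P$ of levels $k+1$ and $k+n$. Both families are covered by $2^{s_1+1}$ planes. Put $g_\omega=|f_\omega|^2*w_\omega$ and
$$Y(X)=\min_\Pi\sum_{\dist(v_\omega,\Pi)\ge\ell_{k+1}}\chi_P^2(X)g_\omega(X).$$
The functions $g_\omega$, $\chi_P^2$ and $Y$ are tempered for $|\cdot|_{P,\ell_{k+1}}$. On each tile $R$ for this norm, choose a plane that attains the minimum at $X_R$.

For the cubes $Q$ met by this plane we use \eqref{2.3} with $N=1$, followed by \eqref{2.4} and \eqref{5.6}. For the others we use \eqref{2.3} with $N=2^{s_1+1}$, and then \eqref{3.2} inside each $Q$ with $\e=2^{-s_1-\Gamma L}$. All their subcubes $\omega$ appear in the sum defining $Y(X_R)$. Summing over the tiles gives
\begin{equation}\label{5.16}
\|\chi_P^2|f_P|^2\|_r\lesssim\bigl(2^{-s(k,k+1)/r'}+2^{-\Gamma L}\bigr)D'm(P)+2^{s_1+C_0(2s_1+\Gamma L)}\|Y\|_r.
\end{equation}

Let $\pi_\omega=m(\omega)/m(P)$ and $\rho_\omega=\chi^3_\omega g_\omega/m(\omega)$. By \eqref{5.2}, up to a negligible term we have $Y\le m(P)\,y$, where
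$$y=\min_\Pi\sum_{\dist(v_\omega,\Pi)\ge\ell_{k+1}}\pi_\omega\rho_\omega.$$
Call $(\omega_0,\dots,\omega_d)$ \emph{transversal} if each $v_{\omega_i}$, $i\ge1$, is at distance at least $\ell_{k+1}$ from the affine span of the preceding ones. Any $d$ slopes lie in a plane. So, choosing the $\omega_i$ one at a time by means of \eqref{2.5}, we get
\begin{equation}\label{5.17}
y^r\lesssim\e^{r-1}\sum\pi_\omega\rho_\omega^r+\e^{-n}\sum_{\text{transversal}}\ \prod_i\pi_{\omega_i}\rho_{\omega_i}^{r/n},\qquad0<\e<1.
\end{equation}

For a transversal tuple, the matrix $(v_{\omega_i}-v_{\omega_0})$ has norm $O(\ell_k)$ and determinant of modulus at least $\ell_{k+1}^d$. Its smallest singular value is therefore $\gtrsim\ell_{k+d}$. We apply Lemma~\ref{multi} with
$$\la=\ell_{k+d},\qquad2^{k_*}=K/4,\qquad a_i\approx D'm(\omega_i),\qquad F_{Q'}=\psi_if_{Q'}\quad(Q'\subset\omega_i).$$
Here $\psi_i^2\approx\chi^3_{\omega_i}$, and $\hat\psi_i$ is supported in the dual unit ball of $|\cdot|_{\omega_i,\ell_{K/2}}$. The last level used is $k+d+K/4$, which lies between $K/4$ and $K/2$. So the $F_{Q'}$ have Fourier support in plates. Since $\omega_i$ has level at most $K/8$, Lemma~\ref{spread}, \eqref{5.6} and \eqref{5.1} allow us to take $\mu\approx2^{-\gamma s_2}$. As $\chi_{\omega_i}^3g_{\omega_i}\lesssim|F_{\omega_i}|^2*w_{\omega_i}$, we conclude that
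$$\Bigl\|\prod_i\rho_{\omega_i}^{1/n}\Bigr\|_r\lesssim2^{-\gamma\alpha^{k_*}s_2}D'.$$
Inserting this in \eqref{5.17} and optimizing in $\e$ gives
$$\|Y\|_r\lesssim2^{-c\alpha^{k_*}s_2}D'm(P),\qquad c=c(n,p)>0.$$

This is where we use $p<p_c$. It means that $\alpha>\frac12$, so $K\alpha^{k_*}=4(2\alpha)^{k_*}$ tends to infinity with $K$. By \eqref{5.15} we can therefore fix $K$, and afterwards $\Gamma_2$, so that
$$c\alpha^{k_*}s_2\ge(2C_0+1)s_1+(C_0+1)\Gamma L.$$
Now \eqref{5.16} and \eqref{5.15} give \eqref{5.13}. This completes the proofs of Proposition~\ref{main} and Theorem~\ref{thm3}.\qed

\section{Applications to flat tori}

Let $2<p<p_c$, and let $Z$ be a $\delta$-separated set within distance $O(\delta^2)$ of $\Sigma$. Apply \eqref{1.3} to $f_\zeta=a_\zeta e^{i\zeta\cdot X}\psi(\delta^2X)$, where $\hat\psi\in C_0^\infty$ and $|\psi|\ge1$ on the unit ball. This gives
\begin{equation}\label{6.1}
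\avg_{|X|\le\delta^{-2}}\Bigl|\sum_{\zeta\in Z}a_\zeta e^{i\zeta\cdot X}\Bigr|^p\lesssim\Bigl(\sum|a_\zeta|^2\Bigr)^{p/2}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm2}]
We may assume that $f=\sum a_ke^{ik\cdot x}$, where $k$ runs over the points of the dual lattice with $|k|\le\la$ and $\la\ge1$. Take
$$n=d+1,\qquad\zeta=\Bigl(\frac k\la,\frac{|k|^2}{2\la^2}\Bigr),\qquad X=(\la x,-2\la^2t),\qquad\delta=\frac c\la,$$
with $c$ small. The ball in \eqref{6.1} contains the region $0\le t\le1$, $|x|\le\la/c$, and has comparable volume. By periodicity in $x$ we obtain \eqref{1.2}, with a constant independent of $\la$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Let $\mathbf 1_I$ be the spectral projection of $-\Delta$ onto an interval $I$. If $I=[\mu^2,\mu^2+1]$ with $\mu\ge1$, the points $k/\mu$ with $|k|^2\in I$ are $c/\mu$-separated and lie within $\mu^{-2}$ of the unit sphere. By \eqref{6.1} and periodicity, $\|\mathbf 1_I\|_{L^2\to L^p}\lesssim1$. Hence for any interval of length $T\ge1$ this norm is $O(T^{1/2})$, for every $p<p_c$. Interpolating between $L^2$ and a larger exponent improves this to $O(T^{1/2-c})$, with $c=c(p)>0$. Summing over dyadic intervals, we get
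$$\bigl\|(|\Delta+\la^2|+T)^{-1/2}\bigr\|_{L^2\to L^p}\lesssim T^{-c},\qquad T\ge1.$$
By duality, $R_T=(-\Delta-\la^2+iT)^{-1}$ therefore satisfies
$$\|R_T\|_{L^{p'}\to L^p}\lesssim T^{-2c},\qquad\|R_T\|_{L^2\to L^p}\lesssim1,$$
uniformly in $\la$.

It is enough to prove \eqref{1.1} for $p$ close to $p_c$. Then $r'\le q$, so that $\|Vu\|_{p'}\lesssim\|V\|_q\|u\|_p$. If $u\in\Dom(H_V)\subset H^1\subset L^p$, we write, as in \cite{BSS},
$$u=R_T(H_V-\la^2+iT)u-R_T(Vu).$$
For $T$ large, depending on $\|V\|_q$, the last term has $L^p$ norm at most $\frac12\|u\|_p$. Since $H_V$ is self-adjoint, $\|(H_V-\la^2+iT)u\|_2\le T\|(H_V-\la^2+i)u\|_2$, and \eqref{1.1} follows. The finitely many eigenfunctions with negative eigenvalues also lie in $L^p$.
\end{proof}

\end{document}
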